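# The second term in Kähler quantization of the Mabuchi distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Sun proved that the rescaled distance between the Hilbert norms of two Kähler potentials converges to their Mabuchi distance. We prove a two-term expansion, for every $L^p$ distance and with no regularity assumption on the connecting geodesic. The second coefficient is given explicitly by K-energies of rooftop envelopes. The expansion extends to singular potentials of finite entropy. The main step is to show that Donaldson's quantized K-energy converges on the whole finite energy space. The same argument shows that Bergman measures of finite entropy potentials converge in relative entropy.

## 1. Introduction

### Notation

Let $X$ be a connected projective manifold of dimension $n$. Let $(L,h_L)$ be a Hermitian line bundle with Kähler curvature form $\omega\in c_1(L)$. Put
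$$dd^c=\tfrac{i}{2\pi}\partial\bar\partial,\quad \omega_u=\omega+dd^cu,\quad V=\int_X\omega^n,\quad \mu_u=V^{-1}\omega_u^n,\quad \mu=\mu_0 .$$
Let $\mathcal H$ be the space of smooth Kähler potentials, and $\mathcal E^1$ the space of $\omega$-psh functions of finite energy. The Mabuchi–Darvas distance $d_p$ is defined by the norms of $L^p(\mu_u)$. We write $P(\psi)$ for the largest $\omega$-psh function below $\psi$, and $P(u,v)=P(\min(u,v))$.

For a smooth closed real $(1,1)$-form $\chi$, put $\bar\chi=nV^{-1}\int\chi\wedge\omega^{n-1}$ and
$$E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j},\qquad E_\chi(u)=\frac1V\sum_{j=0}^{n-1}\int u\,\chi\wedge\omega_u^j\wedge\omega^{n-1-j}.$$
Set $J_\chi=E_\chi-\bar\chi E$. The relative entropy is $\operatorname{Ent}(\nu|\nu')=\int\log(d\nu/d\nu')\,d\nu$, or $+\infty$ if $\nu\not\ll\nu'$. We put $\operatorname{Ent}(u)=\operatorname{Ent}(\mu_u|\mu)$. With $\rho=\operatorname{Ric}\omega\in c_1(X)$, the K-energy is
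$$M=\operatorname{Ent}-J_\rho:\ \mathcal E^1\to(-\infty,+\infty].$$

Fix an auxiliary Hermitian holomorphic line bundle $F$ with curvature form $\eta\in c_1(F)$, and put $\theta=\eta+\rho$. Let $R_k=H^0(X,L^k\otimes F)$ and $N_k=\dim R_k$. A weight $w$ defines a Hermitian form on $R_k$ and a Bergman probability measure:
$$H_k(w)(s,s)=\int|s|^2e^{-kw}\,\mu,\qquad \beta_k(w)=\frac1{N_k}\sum_j|s_j|^2e^{-kw}\mu .$$
Here $(s_j)$ is an $H_k(w)$-orthonormal basis. These make sense for $w\in\mathcal E^1$, because such potentials have zero Lelong numbers. For a positive Hermitian form $G$ on $R_k$, put
$$\ell_k(G)=-\frac1{N_k}\log\frac{\det G}{\det H_k(0)},\qquad \mathcal L_k(w)=\ell_k(H_k(w)).$$
If $e^{-k\lambda_j}$ are the eigenvalues of $G_1$ relative to $G_0$, put
$$d_{p,k}(G_0,G_1)^p=\frac1{N_k}\sum_j|\lambda_j|^p .$$
Finally, for $u\in\mathcal H$ let $\operatorname{Hilb}_k(u)(s,s)=\int|s|^2e^{-ku}\mu_u$.

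### Previous results

Chen and Sun [CS] proved, for trivial $F$ and $u_0,u_1\in\mathcal H$, that
$$d_{2,k}(\operatorname{Hilb}_ku_0,\operatorname{Hilb}_ku_1)\to d_2(u_0,u_1).$$
Berndtsson [Bn2] proved convergence of the empirical measures of the $\lambda_j$, which covers all $p$. Darvas, Lu and Rubinstein [DLR, Theorem 1.2] proved, for trivial $F$ and potentials of finite $p$-energy, that
$$d_{p,k}(H_k(u_0),H_k(u_1))\to d_p(u_0,u_1).\tag{1}$$
Finski gave operator-theoretic refinements [F1] and extensions to big line bundles [F2].

These results identify the leading term. Finer asymptotics are known for regular geodesics, in the toric [SZ] and real-analytic [DZ] settings. In general, however, the geodesic between smooth endpoints is not smooth [LV].

For determinants, $k^{-1}\mathcal L_k(\psi)\to E(P(\psi))$ for continuous $\psi$ by Berman–Boucksom [BBo]. The leading term for finite energy potentials is in [BF, DLR]. For potentials in $\mathcal H$, the next term is given by the K-energy [Do]. Hisamoto [Hi] recently obtained Bergman approximation with error $O(1/k)$ on entropy sublevel sets. Bergman measures are known to converge weakly for potentials of full mass [BD], and in total variation for potentials with bounded Laplacian [BBe].

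### New results

**Theorem A.** *Let $F$ be trivial, $u_0,u_1\in\mathcal H$ and $1\le p<\infty$. Then*
$$d_{p,k}(\operatorname{Hilb}_ku_0,\operatorname{Hilb}_ku_1)^p=d_p(u_0,u_1)^p+\frac{C_p}{k}+o\Big(\frac1k\Big),$$
*where*
$$C_1=b(0),\qquad C_p=p(p-1)\int_0^\infty\tau^{p-2}\,b(\tau)\,d\tau\quad(p>1),\tag{2}$$
$$b(\tau)=\tfrac12\big[M(P(u_0,u_1+\tau))+M(P(u_0+\tau,u_1))-M(u_0)-M(u_1)\big].$$
*For every $(X,L)$ and every $p$ there are pairs with $C_p\ne0$. Thus the rate $1/k$ is optimal.*

The function $b$ is bounded and vanishes for $\tau\ge\|u_0-u_1\|_\infty$. The leading term for $p=2$ is the theorem of Chen and Sun.

For singular endpoints and general reference measures, define
$$A(u,g)=\tfrac12M(u)+J_\theta(u)+\int g\,\mu_u ,$$
for $u\in\mathcal E^1$ and $g$ a bounded Borel function.

**Theorem B.** *Let $F$ be arbitrary, let $u_0,u_1\in\mathcal E^1$ have finite entropy, and let $g_0,g_1$ be bounded Borel functions. Let $e^{-k\lambda_j}$ be the eigenvalues of $G_{1,k}$ relative to $G_{0,k}$, where $G_{i,k}=H_k(u_i+g_i/k)$. For $\tau\in\mathbb R$ put $P_\tau=P(u_0,u_1-\tau)$ and*
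$$g^\tau=\begin{cases}g_0&\text{on }\{u_0<u_1-\tau\},\\ g_1&\text{on }\{u_0>u_1-\tau\},\\ \min(g_0,g_1)&\text{on }\{u_0=u_1-\tau\}.\end{cases}$$
*Then, for every $\tau\in\mathbb R$,*
$$\frac1{N_k}\sum_j(\tau-\lambda_j)_+=E(u_0)-E(P_\tau)+\frac{A(u_0,g_0)-A(P_\tau,g^\tau)}k+o\Big(\frac1k\Big).\tag{3}$$
*Moreover, the expansion*
$$d_{p,k}(G_{0,k},G_{1,k})^p=d_p(u_0,u_1)^p+C_p/k+o(1/k)$$
*holds for $p=1$, and for all $1\le p<\infty$ if $u_0,u_1$ are bounded. Here $C_p$ is given by (2) with*
$$b(\tau)=A(u_0,g_0)+A(u_1,g_1)-A(P_\tau,g^\tau)-A(P_{-\tau},g^{-\tau}).\tag{4}$$

Both theorems follow from an expansion of determinants.

**Theorem C.** *Let $u\in\mathcal E^1$.*

*(i) We have $\mathcal L_k(u)-kE(u)\to\frac12M(u)+J_\theta(u)$ in $(-\infty,+\infty]$.*

*(ii) Suppose $\operatorname{Ent}(u)<\infty$. Let $\psi\ge u$ be a Borel function, bounded above, with $\psi=u$ $\mu_u$-almost everywhere. Let $h_k$ be uniformly bounded Borel functions converging $\mu$-almost everywhere to $h$, and put $w_k=\psi+h_k/k$. Then*
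$$\mathcal L_k(w_k)=kE(u)+A(u,h)+o(1),\qquad \operatorname{Ent}\big(\mu_u\,|\,\beta_k(w_k)\big)\to0 .$$

*(iii) For each $B$ there are $C_B$ and $k_0$ with the following property. If $u,\psi$ are as in (ii), and $\|u\|_\infty$, $\|\psi\|_\infty$, $\|h\|_\infty$, $\operatorname{Ent}(u)$ are at most $B$, then $|\mathcal L_k(\psi+h/k)-kE(u)|\le C_B$ for $k\geq k_0$.*

By (i), finite entropy cannot be dropped from Theorem B. Indeed, if $u\le0$ has infinite entropy, then
$$k\big(d_{1,k}(H_k(0),H_k(u))-d_1(0,u)\big)=kE(u)-\mathcal L_k(u)\to-\infty .$$

Part (ii) applies to $u=P(\psi)$ for any smooth $\psi$, with no curvature assumption (see (F4) below). It gives the second term in the Berman–Boucksom theorem:
$$\mathcal L_k(\psi)=kE(P(\psi))+\tfrac12M(P(\psi))+J_\theta(P(\psi))+o(1).$$
This is the analogue, in all dimensions, of the entropy term in the free energy of planar Coulomb gases [LS, BBNY].

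### Method

There are two convex quantizations of the K-energy, one on potentials and one on Hermitian forms [Do, Bn1]. Their tangent inequalities at a fixed reference metric were used in [BF, BBGZ, Hi], and they lose a bounded amount.

We add a convex penalty and take tangents at twisted constant scalar curvature metrics, which exist by Chen–Cheng [CC]. This gives sharp lower bounds for both functionals at a singular potential. An exact identity bounds their sum above in terms of the entropy, and forces both lower bounds to be attained. The relative spectrum is then recovered from $\det(G_0+e^{k\tau}G_1)$.

## 2. Results used

For $v\in\mathcal H$ let $S_v=\operatorname{tr}_{\omega_v}\operatorname{Ric}\omega_v$, with mean $\bar S$. Put
$$\Lambda_v\chi=\operatorname{tr}_{\omega_v}\chi-\bar\chi,\qquad M_\chi=M+J_\chi,\qquad a_\chi(v)=-(S_v-\bar S)+\Lambda_v\chi .$$
The differentials of $E$, $J_\chi$ and $M_\chi$ at $v$ are $\mu_v$, $(\Lambda_v\chi)\mu_v$ and $a_\chi(v)\mu_v$, respectively.

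For $u,w\in\mathcal E^1$ put
$$D(u,w)=\int(w-u)\mu_u-E(w)+E(u),\qquad I(u,w)=D(u,w)+D(w,u).$$
The functionals $D,I,J_\chi,M$ are unchanged when constants are added to their arguments. For $\varphi\in\mathcal H$, differentiation in $w$ gives
$$D(w,\varphi)=J_{\omega_\varphi}(w)-J_{\omega_\varphi}(\varphi),\qquad\text{in particular}\quad J_\omega(w)=E(w)-\int w\,\mu_w .\tag{5}$$

**(F1) Finite energy theory** [BBGZ, BBEGZ, Da, BDL]. Every $u\in\mathcal E^1$ is a decreasing limit, and hence a $d_1$-limit, of elements of $\mathcal H$. The functionals $E,E_\chi,D,I$ are $d_1$-continuous, and $\operatorname{Ent}$ is lower semicontinuous. If $I(u_j,u)\to0$, then $u_j-\sup u_j\to u-\sup u$ in $d_1$. We have
$$0\le\tfrac1{n+1}I\le D\le I,\qquad I(u,w)\le c_n\big(I(u,v)+I(v,w)\big),\qquad |J_\chi(w)|\le C_\chi(1+I(0,w)).$$
Also $d_1(u,w)=E(u)+E(w)-2E(P(u,w))$, and $d_1(0,w)\le C(1+I(0,w))$ when $E(w)=0$.

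**(F2) Convexity** [Ch, Da, BBe, Bn1]. A path $w_t$ is a subgeodesic if $(x,z)\mapsto w_{\operatorname{Re}z}(x)$ is psh with respect to the pullback of $\omega$. Along bounded subgeodesics $E$ is convex, and so is $E_\chi$ if $\chi\ge0$.

Any $v,w\in\mathcal H$ are joined by Chen's geodesic $w_t$. It is a subgeodesic of class $C^1$ on $X\times[0,1]$, the function $E(w_t)$ is affine, and $d_1(v,w)=\int|\dot w_0|\mu_v$.

If $c\omega+\theta>0$ and $k>c$, then $\mathcal L_k((1-c/k)w_t)$ is convex along bounded subgeodesics. This is Berndtsson's positivity theorem for $L^k\otimes F\otimes K_X^{-1}$. See also [BF, DLR] for non-smooth weights.

**(F3) Twisted cscK metrics** [CC, Theorem 4.1]. Let $\chi$ be a Kähler form. Suppose $M_\chi(w)\to\infty$ as $d_1(0,w)\to\infty$ in $\mathcal H\cap\{E=0\}$. Then $a_\chi(v)=0$ for some $v\in\mathcal H$.

**(F4) Envelopes.** If $\psi$ is smooth, then $\omega+dd^c\psi\geq 0$ on $\{P(\psi)=\psi\}$, and by [Be]
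$$\mu_{P(\psi)}=1_{\{P(\psi)=\psi\}}V^{-1}(\omega+dd^c\psi)^n .$$
If $u,v\in\mathcal E^1$, then $P=P(u,v)\in\mathcal E^1$, and by [Da, DDL]
$$\mu_P\le1_{\{P=u\}}\mu_u+1_{\{P=v\}}\mu_v.\tag{6}$$
If $u,v\in\mathcal H$, then $P(u,v)$ has bounded Laplacian [DR].

**(F5) The smooth Bergman expansion** [MM, Theorems 4.1.1 and 4.1.2]. Let $F'$ be a Hermitian line bundle with curvature $\eta'$, and let $v\in\mathcal H$. The Bergman probability measure of $\int|s|^2e^{-mv}\mu_v$ on $H^0(X,L^m\otimes F')$ is
$$\Big(1+\frac1m\Big(\frac{S_v-\bar S}2+\Lambda_v\eta'\Big)+O(m^{-2})\Big)\mu_v .$$
The expansion holds in every $C^r$ norm, uniformly in compact smooth families of data.

We use (F5) in two forms. Fix an integer $c>0$ such that
$$\chi_-=2(c\omega+\theta)>0,\qquad \chi_+=2(c\omega-\eta)>0 .$$
First take $m=k-c$ and $F'=F\otimes L^c$, with its metric multiplied by $\mu/\mu_v$. Then $\eta'=c\omega+\theta-\operatorname{Ric}\omega_v$, so
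$$\beta_k\Big(\frac mk v\Big)=\Big(1+\frac{a_{\chi_-}(v)}{2m}+O(k^{-2})\Big)\mu_v\qquad(m=k-c).\tag{7}$$
Next take $m=k+c$ and $F'=F\otimes L^{-c}$. If $(s_j)$ is orthonormal for the form $Q_k(v)(s,s)=\int|s|^2e^{-mv}\mu_v$ on $R_k$, then
$$B_k(v):=\frac1{N_k}\sum_j|s_j|^2e^{-mv}=1-\frac{a_{\chi_+}(v)}{2m}+O(k^{-2})\qquad(m=k+c).\tag{8}$$

## 3. Supporting triples

Let $\chi$ be a Kähler form. A *supporting triple for $\chi$* is a triple $(T,\varphi,v)$ with $T>0$ and $\varphi,v\in\mathcal H$, such that
$$a_\chi(v)+T\Lambda_v\omega_\varphi=0.\tag{9}$$
Its *level* is $\kappa=M_\chi(v)+TD(v,\varphi)$. By (5), equation (9) says that $v$ is a critical point of $M_\chi+TD(\cdot,\varphi)$.

**Lemma 1.** *For every $u\in\mathcal E^1$ there are supporting triples $(T_j,\varphi_j,v_j)$ for $\chi$, with levels $\kappa_j$, such that*
$$T_jI(u,\varphi_j)\to0,\qquad\liminf_j\kappa_j\ge M_\chi(u).$$

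*Proof.* Take $T_j=j$, and choose $\varphi_j\in\mathcal H$ with $I(u,\varphi_j)\le j^{-2}$. Put $\delta=1/((n+1)c_n)$. By (F1) and $\operatorname{Ent}\ge0$, there is $C_0=C_0(u,\chi)$ such that for all $w\in\mathcal E^1$,
$$M_\chi(w)\ge-C_0(1+I(u,w)),\qquad D(w,\varphi_j)\ge\delta I(u,w)-j^{-2}.$$
Hence
$$M_\chi(w)+jD(w,\varphi_j)\ge(j\delta-C_0)I(u,w)-C_0-1.\tag{10}$$
The left side differs from $M_{\chi+j\omega_{\varphi_j}}(w)$ by a constant. For $j>C_0/\delta$ it is proper by (F1), so (F3) gives a solution $v_j$ of (9).

Consider any subsequence along which $\kappa_j$ is bounded above. By (10), $I(u,v_j)\to0$ along it. Since $\kappa_j\ge M_\chi(v_j)$, lower semicontinuity gives $\liminf\kappa_j\ge M_\chi(u)$ along that subsequence. This proves the claim, including when $M_\chi(u)=\infty$. ∎

In the next two propositions, the constants depend on the triple but not on $w$ or $G$. We will always let $k\to\infty$ before changing the triple.

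**Proposition 2.** *Let $(T,\varphi,v)$ be a supporting triple for $\chi_-$, of level $\kappa$, and put $m=k-c$. There are $C,k_0$ such that for $k\ge k_0$ and all $w\in\mathcal E^1$,*
$$\mathcal L_k\Big(\frac mkw\Big)-mE(w)+\frac T2D(w,\varphi)\ge\frac\kappa2-\frac Ck\big(1+d_1(v,w)\big).$$

*Proof.* Call the left side $\Phi(w)$. Integrating (7) along the path $tv$ gives
$$\mathcal L_k\Big(\frac mkv\Big)-mE(v)=m\int_0^1\!\!\int_X v\,\Big(\beta_k\Big(\frac mk tv\Big)-\mu_{tv}\Big)dt=\frac12M_{\chi_-}(v)+O(k^{-1}).$$
Thus $\Phi(v)=\kappa/2+O(k^{-1})$.

Suppose $w\in\mathcal H$, and let $w_t$ be Chen's geodesic from $v$ to $w$. By (F2) and (5), $\Phi(w_t)$ is convex.

The usual first variation formulas hold at $t=0$. For instance,
$$E_\chi(w_t)-E_\chi(v)=\frac1V\sum_{j=0}^{n-1}\int(w_t-v)\,\chi\wedge\omega_{w_t}^j\wedge\omega_v^{n-1-j}.$$
Here $(w_t-v)/t$ converges uniformly to the continuous function $\dot w_0$, and the measures converge weakly with bounded mass. Therefore, by (7) and (9),
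$$\frac d{dt}\Big|_{0^+}\Phi(w_t)=\int\dot w_0\Big(\frac{a_{\chi_-}(v)+T\Lambda_v\omega_\varphi}2+O(k^{-1})\Big)\mu_v\ge-\frac Ckd_1(v,w).$$
Convexity proves the inequality for $w\in\mathcal H$. For fixed $k$, all terms converge along a sequence in $\mathcal H$ decreasing to $w\in\mathcal E^1$. This proves the general case. ∎

For a positive Hermitian form $G$ on $R_k$, with orthonormal basis $(s_j)$, put
$$\operatorname{FS}(G)=\frac1{k+c}\log\Big(\frac1{N_k}\sum_j|s_j|^2\Big).$$
Since $c\omega-\eta>0$, this belongs to $\mathcal H$ as soon as $L^k\otimes F$ is globally generated.

**Proposition 3.** *Let $(T,\varphi,v)$ be a supporting triple for $\chi_+$, of level $\kappa$, and put $m=k+c$. There are $C,k_0$ such that for $k\ge k_0$ and all $G$,*
$$mE(\operatorname{FS}G)-\ell_k(G)+\frac T2D(\operatorname{FS}G,\varphi)\ge\frac\kappa2-\frac Ck\big(1+d_{1,k}(H_k(0),G)\big).$$

*Proof.* Call the left side $\Psi(G)$, and put $G_0=Q_k(v)$. We have $Q_k(0)=H_k(0)$ and
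$$\frac d{dt}\ell_k(Q_k(tv))=\int\big(mv-\operatorname{tr}_{\omega_{tv}}dd^cv\big)B_k(tv)\,\mu_{tv}.$$
The Laplacian has mean zero with respect to $\mu_{tv}$. So (8) gives
$$\ell_k(G_0)=mE(v)-\tfrac12M_{\chi_+}(v)+O(k^{-1}).$$
Also $f_0:=\operatorname{FS}(G_0)=v+m^{-1}\log B_k(v)$ equals $v+O(k^{-2})$ in $C^2$. Thus $\Psi(G_0)=\kappa/2+O(k^{-1})$.

Choose a $G_0$-orthonormal basis $(s_j)$ in which $G=\operatorname{diag}(e^{-k\lambda_j})$. Put $G_t=\operatorname{diag}(e^{-tk\lambda_j})$. Then $\ell_k(G_t)$ is affine, and
$$f_t=\operatorname{FS}(G_t)=\frac1m\log\Big(\frac1{N_k}\sum_je^{tk\lambda_j}|s_j|^2\Big)$$
is a subgeodesic. By (5), up to an affine function of $t$,
$$\Psi(G_t)=\Big(m-\frac{nT}2\Big)E(f_t)+\frac T2E_{\omega_\varphi}(f_t).$$
This is convex when $m\ge nT/2$.

Put $q=N_k^{-1}\sum_jk\lambda_j|s_j|^2e^{-mv}$. Then
$$\dot f_0=\frac q{mB_k(v)},\qquad\frac d{dt}\ell_k(G_t)=\int q\,\mu_v,\qquad\int|q|\,\mu_v\le k\,d_{1,k}(G_0,G).$$
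Using (8), (9) and $f_0=v+O(k^{-2})$, we obtain
$$\begin{aligned}\frac d{dt}\Big|_{0}\Psi(G_t)&=\int\frac q{B_k(v)}\Big(1+\frac T{2m}\Lambda_{f_0}\omega_\varphi\Big)\mu_{f_0}-\int q\,\mu_v\\&=\int q\Big(\frac{a_{\chi_+}(v)+T\Lambda_v\omega_\varphi}{2m}+O(k^{-2})\Big)\mu_v\ \ge\ -\frac Ck\,d_{1,k}(G_0,G).\end{aligned}$$
Finally, $e^{-Ck}H_k(0)\le G_0\le e^{Ck}H_k(0)$. By the min-max principle, $d_{1,k}(G_0,G)\le C+d_{1,k}(H_k(0),G)$. Convexity completes the proof. ∎

## 4. Two auxiliary lemmas

The first lemma absorbs the factor $m/k$ in Proposition 2. The use of $P(tu)$ to gain positivity follows [DLR].

**Lemma 4.** *Let $u\in\mathcal E^1$ with $u\le-1$, and let $t>1$. There is $u^t\in\mathcal E^1$ with $t\inf u\le u^t\le tu$ and*
$$E(u^t)\ge E(u)+(t-1)t^n\int u\,\mu_u.$$
*In particular, $d_1(u^t,u)=E(u)-E(u^t)\to0$ as $t\downarrow1$.*

*Proof.* First let $u\in\mathcal H$ with $u\le0$, and take $u^t=P(tu)$. On the contact set we have $0\le\omega+t\,dd^cu\le t\omega_u$. By (F4), $\mu_{u^t}\le t^n1_{\{u^t=tu\}}\mu_u$. Since $D(u^t,u)\ge0$,
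$$E(u^t)-E(u)\ge\int(u^t-u)\mu_{u^t}\ge(t-1)t^n\int u\,\mu_u .$$
In general, take $u_j\in\mathcal H$ decreasing to $u$. Then $u_j\le0$ for large $j$. The potentials $P(tu_j)$ decrease, and their energies are bounded below by the inequality just proved. Their limit $u^t$ therefore lies in $\mathcal E^1$, and the inequalities pass to the limit. ∎

The second lemma is a Szegő-type theorem. It rests on the concentration of Bergman kernels of general measures along the diagonal, a principle due to Finski [F3]. We include a proof of what we need.

**Lemma 5.** *Let $u\in\mathcal E^1$, and suppose $\beta_k(u)\to\mu_u$ in total variation. If $h_k$ are uniformly bounded and converge $\mu_u$-almost everywhere to $h$, then*
$$\mathcal L_k(u+h_k/k)-\mathcal L_k(u)\to\int h\,\mu_u .$$

*Proof.* Let $K_k(x,y)$ be the reproducing kernel of $H_k(u)$. Then
$$\gamma_k=N_k^{-1}|K_k(x,y)|^2e^{-ku(x)-ku(y)}\mu\otimes\mu$$
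is a probability measure on $X\times X$, and both its marginals are $\beta_k(u)$.

Let $f$ be a bounded function with values in Hermitian $r\times r$ matrices. Let $\mathsf T(f)$ be the operator on $R_k\otimes\mathbb C^r$ given by multiplication by $f$ followed by orthogonal projection. Writing traces in terms of $K_k$ gives
$$\frac1{N_k}\Big(\operatorname{Tr}\mathsf T(f^2)-\operatorname{Tr}\big(\mathsf T(f)^2\big)\Big)=\frac12\iint\|f(x)-f(y)\|_{HS}^2\,d\gamma_k.\tag{11}$$

Choose $d$ with $L^d$ very ample, and a basis $\sigma_1,\dots,\sigma_r$ of its sections. Let $\Pi(x)$ be the orthogonal projection of $\mathbb C^r$ onto the line $[\sigma_1(x):\dots:\sigma_r(x)]$. Then $\Pi^2=\Pi$ and $\operatorname{Tr}\mathsf T(\Pi)=N_k$. The self-adjoint operator $\mathsf T(\Pi)$ fixes $(\sigma_1s,\dots,\sigma_rs)$ for every $s\in R_{k-d}$. Hence $\operatorname{Tr}(\mathsf T(\Pi)^2)\ge N_{k-d}$, and (11) gives
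$$\iint\|\Pi(x)-\Pi(y)\|_{HS}^2\,d\gamma_k\le2(1-N_{k-d}/N_k)\to0 .$$
Since $\Pi$ is continuous and injective, the mass of $\gamma_k$ outside any neighbourhood of the diagonal tends to zero.

Put $f_k=e^{-h_k}$. For any continuous function $\tilde f$, this concentration and the total variation convergence give
$$\limsup_k\|f_k(x)-f_k(y)\|_{L^2(\gamma_k)}\le2\limsup_k\|f_k-\tilde f\|_{L^2(\beta_k(u))}=2\|e^{-h}-\tilde f\|_{L^2(\mu_u)} .$$
The right side can be made arbitrarily small. So (11), with $f=f_k$, tends to zero.

Let $(s_j)$ be an orthonormal eigenbasis of $\mathsf T(f_k)$, and put $\pi_j=|s_j|^2e^{-ku}\mu$. The eigenvalues are $t_j=\int f_k\,\pi_j$. The functions $f_k$ take values in a fixed compact subset of $(0,\infty)$. Taylor's formula for $\log$ at $t_j$ therefore gives
$$\Big|\log t_j+\int h_k\,\pi_j\Big|\le C\Big(\int f_k^2\,\pi_j-t_j^2\Big).$$
Averaging over $j$ and using (11), we get
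$$\mathcal L_k(u+h_k/k)-\mathcal L_k(u)=-\frac1{N_k}\sum_j\log t_j=\int h_k\,\beta_k(u)+o(1).$$
The last integral converges to $\int h\,\mu_u$. ∎

## 5. Proof of Theorem C

**Step 1: the lower bound.** The quantity $\mathcal L_k(u)-kE(u)$ is unchanged by adding a constant to $u$. So in this step we may assume $u\le-1$.

Fix a supporting triple for $\chi_-$. Put $m=k-c$ and $t=k/m$, and let $u^t$ be given by Lemma 4. Then $\frac mku^t\le u$ and $m(t-1)=c$. Since $\mathcal L_k$ is increasing, Proposition 2 applied to $u^t$ gives
$$\mathcal L_k(u)-kE(u)\ge-cE(u)+ct^n\int u\,\mu_u+\frac\kappa2-\frac T2D(u^t,\varphi)-\frac Ck\big(1+d_1(v,u^t)\big).\tag{12}$$
As $k\to\infty$, the right side tends to $-cJ_\omega(u)+\frac\kappa2-\frac T2D(u,\varphi)$, by (5) and Lemma 4. Now use the triples of Lemma 1:
$$\liminf_k\big(\mathcal L_k(u)-kE(u)\big)\ge\tfrac12M_{\chi_-}(u)-cJ_\omega(u)=A(u,0).\tag{13}$$
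This proves (i) when $\operatorname{Ent}(u)=\infty$. From now on the entropy is finite, so $\mu_u\ll\mu$.

**Step 2: the upper bound.** Let $w_k$ be as in (ii). Put $m=k+c$, $G=H_k(w_k)$, $f=\operatorname{FS}(G)$ and $\beta=\beta_k(w_k)$. By the definitions,
$$mf=kw_k+\log(d\beta/d\mu)$$
almost everywhere. Also $kw_k=ku+h_k$ holds $\mu_u$-almost everywhere. Integration gives
$$m\int(f-u)\mu_u=-c\int u\,\mu_u+\int h_k\,\mu_u+\operatorname{Ent}(u)-\operatorname{Ent}(\mu_u|\beta),$$
with all terms finite. The left side equals $m\big(D(u,f)+E(f)-E(u)\big)$. Using (5), we obtain the exact identity
$$\begin{aligned}\mathcal L_k(w_k)-kE(u)+\operatorname{Ent}(\mu_u|\beta)={}&\operatorname{Ent}(u)+cJ_\omega(u)+\int h_k\,\mu_u\\&-\big[mE(f)-\ell_k(G)+mD(u,f)\big].\end{aligned}\tag{14}$$

Fix a supporting triple for $\chi_+$. When $m\ge(n+1)c_nT/2$, (F1) gives
$$\tfrac T2D(f,\varphi)\le mD(u,f)+\tfrac{c_n}2TI(u,\varphi).$$
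By Proposition 3, the bracket in (14) is therefore at least
$$\frac\kappa2-\frac{c_n}2TI(u,\varphi)-\frac Ck\big(1+d_{1,k}(H_k(0),G)\big).\tag{15}$$

To bound the last distance, choose $B'\ge0$ with $w_k\le B'$ for all $k$. The exponents $\lambda_j$ of $G$ relative to $H_k(0)$ are at most $B'$, so $|\lambda_j|\le 2B'-\lambda_j$. Their mean is $\mathcal L_k(w_k)/k$. Thus
$$d_{1,k}(H_k(0),G)\le2B'-\frac{\mathcal L_k(w_k)}k\le2B'-\frac{\mathcal L_k(u)-\|h_k\|_\infty}k.\tag{16}$$
This is bounded above, by Step 1.

Let $k\to\infty$ in (14) and (15), and then use the triples of Lemma 1. Since $\operatorname{Ent}=M+J_\rho$, we have
$$\operatorname{Ent}+cJ_\omega-\tfrac12M_{\chi_+}=\tfrac12M+J_\rho+J_\eta=\tfrac12M+J_\theta .$$
We conclude that
$$\limsup_k\Big(\mathcal L_k(w_k)-kE(u)+\operatorname{Ent}\big(\mu_u|\beta_k(w_k)\big)\Big)\le A(u,h).\tag{17}$$

**Step 3: parts (i) and (ii).** First take $w_k=u$. Relative entropy is nonnegative, so (13) and (17) prove (i). They also give $\operatorname{Ent}(\mu_u|\beta_k(u))\to0$. By Pinsker's inequality, $\beta_k(u)\to\mu_u$ in total variation.

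Lemma 5 now applies. For general $w_k$ it gives
$$\mathcal L_k(w_k)\ge\mathcal L_k(u+h_k/k)=kE(u)+A(u,h)+o(1).$$
Together with (17), this proves both assertions of (ii).

**Step 4: part (iii).** Fix one supporting triple for $\chi_-$ and one for $\chi_+$, independently of $u$.

Apply (12) to $u-B-1$, with $k\ge2c$. By Lemma 4, all potentials on its right side are bounded in terms of $B$. Hence $\mathcal L_k(u)-kE(u)\ge-C_B$. Since $\mathcal L_k(\psi+h/k)\ge\mathcal L_k(u)-B$, the lower bound follows.

The upper bound then follows from (14), (15) and (16). Indeed, $\operatorname{Ent}(u)$, $J_\omega(u)$ and $I(u,\varphi)$ are all bounded in terms of $B$. ∎

## 6. Proof of Theorem B

**Step 1: a smoothed form of (3).** Replacing $u_1$ by $u_1-\tau$ replaces $\lambda_j$ by $\lambda_j-\tau$. So to prove (3) we may take $\tau=0$.

Put $P=P(u_0,u_1)$ and $\psi=\min(u_0,u_1)$. By (6), $P=\psi$ holds $\mu_P$-almost everywhere, and $\mu_P\le\mu_{u_0}+\mu_{u_1}$. In particular, $\operatorname{Ent}(P)$ is bounded in terms of $\operatorname{Ent}(u_0)$ and $\operatorname{Ent}(u_1)$.

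For $s\in\mathbb R$ we have $G_{0,k}+e^sG_{1,k}=H_k(\psi+h_{k,s}/k)$, where almost everywhere
$$h_{k,s}=-\log\big(e^{-g_0-k(u_0-\psi)}+e^{s-g_1-k(u_1-\psi)}\big).$$
These functions satisfy $|h_{k,s}|\le\max_i\|g_i\|_\infty+|s|+\log2$. Put $\zeta(x)=\log(1+e^x)$. As $k\to\infty$, the functions $h_{k,s}$ converge almost everywhere to
$$h^{(s)}=\begin{cases}g_0&\text{on }\{u_0<u_1\},\\ g_1-s&\text{on }\{u_0>u_1\},\\ g_0-\zeta(g_0-g_1+s)&\text{on }\{u_0=u_1\}.\end{cases}$$
Let $\nu_k=N_k^{-1}\sum_j\delta_{-k\lambda_j}$. Two applications of Theorem C(ii) give
$$\begin{aligned}\int\zeta(x+s)\,d\nu_k(x)&=\ell_k(G_{0,k})-\ell_k(G_{0,k}+e^sG_{1,k})\\&=k\big(E(u_0)-E(P)\big)+A(u_0,g_0)-A(P,h^{(s)})+o(1).\end{aligned}\tag{18}$$

**Step 2: removing the smoothing.** Let $\nu$ be the push-forward of $1_{\{u_0=u_1\}}\mu_P$ by $g_0-g_1$. Put
$$\xi(x)=\zeta(x+1)-2\zeta(x)+\zeta(x-1).$$
Taking second differences in $s$ in (18) gives
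$$\int\xi(x+s)\,d\nu_k(x)\to\int\xi(x+s)\,d\nu(x)\qquad\text{for every }s .$$
The function $\xi$ is positive and decays exponentially. Its Fourier transform is therefore real-analytic and not identically zero, so its zeros are isolated.

Any vague limit point $\nu'$ of $(\nu_k)$ is a finite measure satisfying $\int\xi(x+s)\,d(\nu'-\nu)(x)=0$ for all $s$. Hence the Fourier transforms of $\nu'$ and $\nu$ agree on a dense set, and $\nu'=\nu$. Thus $\nu_k\to\nu$ vaguely.

The continuous function $r(x)=\zeta(x)-x_+$ vanishes at infinity, so $\int r\,d\nu_k\to\int r\,d\nu$. Subtract this from (18) with $s=0$. On $\{u_0=u_1\}$ we have
$$h^{(0)}+r(g_0-g_1)=\min(g_0,g_1).$$
Therefore
$$\int x_+\,d\nu_k=k\big(E(u_0)-E(P)\big)+A(u_0,g_0)-A(P,g^0)+o(1).$$
Dividing by $k$ gives (3).

**Step 3: distances.** Fix $\tau\ge0$. Apply (3) at $-\tau$, once as stated and once with the endpoints exchanged. Note that $P(u_1,u_0+\tau)=P_\tau+\tau$. Adding the two expansions gives
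$$W_k(\tau):=\frac1{N_k}\sum_j(|\lambda_j|-\tau)_+=W(\tau)+\frac{b(\tau)}k+o\Big(\frac1k\Big).\tag{19}$$
Here $b$ is given by (4), and
$$W(\tau)=E(u_0)+E(u_1)-E(P_{-\tau})-E(P_\tau)-\tau .$$
Since $W(0)=d_1(u_0,u_1)$, the case $p=1$ follows.

Now let $u_0,u_1$ be bounded, and let $p>1$. Choose $\tau_0>\|u_0-u_1\|_\infty+\|g_0-g_1\|_\infty$. For $\tau\ge\tau_0$ we have $W_k(\tau)=0$ for all $k$, and hence $W(\tau)=b(\tau)=0$.

For $|\tau|\le\tau_0$, the potentials $P_\tau$ and $\min(u_0,u_1-\tau)$ are uniformly bounded. So are the entropies $\operatorname{Ent}(P_\tau)$ and the functions $h_{k,0}$. Use Theorem C(iii) in (18), together with $0\le r\le\log2$. This gives
$$k|W_k(\tau)-W(\tau)|\le C\qquad(0\le\tau\le\tau_0,\ k\ge k_0).$$

We have $|\lambda|^p=p(p-1)\int_0^\infty\tau^{p-2}(|\lambda|-\tau)_+\,d\tau$. So (19) and dominated convergence give
$$d_{p,k}(G_{0,k},G_{1,k})^p=p(p-1)\int_0^\infty\tau^{p-2}W(\tau)\,d\tau+\frac{C_p}k+o\Big(\frac1k\Big).$$
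The leading term does not depend on $F,g_0,g_1$. Taking these trivial, (1) identifies it with $d_p(u_0,u_1)^p$. ∎

## 7. Proof of Theorem A

Take $F$ trivial, so that $\theta=\rho$. Put $g_i=-\log(\mu_{u_i}/\mu)$. Then $G_{i,k}=\operatorname{Hilb}_k(u_i)$, and
$$A(u_i,g_i)=\tfrac12M(u_i)+J_\rho(u_i)-\operatorname{Ent}(u_i)=-\tfrac12M(u_i).$$

By (F4), $P_\tau$ has bounded Laplacian. So it lies in $W^{2,q}$ for all finite $q$, and its Monge–Ampère measure is computed from its almost everywhere second derivatives. The second derivatives of two $W^{2,q}$ functions agree almost everywhere on the set where the functions agree.

Thus $\mu_{P_\tau}=e^{-g_0}\mu$ on $\{P_\tau=u_0\}$, and $\mu_{P_\tau}=e^{-g_1}\mu$ on $\{P_\tau=u_1-\tau\}$. In particular, $g_0=g_1$ almost everywhere on the intersection of these sets. By (6), their union carries $\mu_{P_\tau}$. It follows that $\int g^\tau\mu_{P_\tau}=-\operatorname{Ent}(P_\tau)$, and so
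$$A(P_\tau,g^\tau)=-\tfrac12M(P_\tau).$$
Since $M$ is invariant under adding constants, (4) becomes the function $b$ of Theorem A. The expansion now follows from Theorem B.

It remains to prove optimality. The functional $M$ is not constant on $\mathcal H$, because the linearization of the scalar curvature is a nonzero fourth order operator. Choose $u_0,u_1\in\mathcal H$ with $M(u_0)\ne M(u_1)$, and put $B=\|u_0-u_1\|_\infty$.

Consider the pair $(u_0,u_1+a)$ with $a>B$. Its function $b$ equals $\frac12(M(u_0)-M(u_1))$ on $[0,a-B]$, vanishes on $[a+B,\infty)$, and is bounded independently of $a$. Hence, as $a\to\infty$,
$$a^{1-p}C_p\to\tfrac p2\big(M(u_0)-M(u_1)\big)\neq0 .$$
So $C_p\ne0$ for large $a$. ∎

## References

- [BBNY] R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, *The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem*, Adv. Theor. Math. Phys. 23 (2019).
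- [Be] R. Berman, *Bergman kernels and equilibrium measures for line bundles over projective manifolds*, Amer. J. Math. 131 (2009).
- [BBe] R. Berman, B. Berndtsson, *Convexity of the K-energy on the space of Kähler metrics and uniqueness of extremal metrics*, J. Amer. Math. Soc. 30 (2017).
- [BBo] R. Berman, S. Boucksom, *Growth of balls of holomorphic sections and energy at equilibrium*, Invent. Math. 181 (2010).
- [BBEGZ] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Kähler–Einstein metrics and the Kähler–Ricci flow on log Fano varieties*, J. Reine Angew. Math. 751 (2019).
- [BBGZ] R. Berman, S. Boucksom, V. Guedj, A. Zeriahi, *A variational approach to complex Monge–Ampère equations*, Publ. Math. IHÉS 117 (2013).
- [BDL] R. Berman, T. Darvas, C. H. Lu, *Convexity of the extended K-energy and the large time behavior of the weak Calabi flow*, Geom. Topol. 21 (2017).
- [BF] R. Berman, G. Freixas i Montplet, *An arithmetic Hilbert–Samuel theorem for singular hermitian line bundles and cusp forms*, Compos. Math. 150 (2014).
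- [Bn1] B. Berndtsson, *Curvature of vector bundles associated to holomorphic fibrations*, Ann. of Math. 169 (2009).
- [Bn2] B. Berndtsson, *Probability measures related to geodesics in the space of Kähler metrics*, arXiv:0907.1806.
- [BD] Z. Błocki, T. Darvas, *Sharp $C^{1,\bar1}$ estimates in Kähler quantization and non-pluripolar Radon measures*, arXiv:2602.03111.
- [Ch] X. X. Chen, *The space of Kähler metrics*, J. Differential Geom. 56 (2000).
- [CC] X. X. Chen, J. Cheng, *On the constant scalar curvature Kähler metrics (II): existence results*, J. Amer. Math. Soc. 34 (2021).
- [CS] X. X. Chen, S. Sun, *Space of Kähler metrics (V): Kähler quantization*, in Metric and Differential Geometry, Progr. Math. 297 (2012).
- [Da] T. Darvas, *The Mabuchi geometry of finite energy classes*, Adv. Math. 285 (2015).
- [DDL] T. Darvas, E. Di Nezza, C. H. Lu, *Monotonicity of nonpluripolar products and complex Monge–Ampère equations with prescribed singularity*, Anal. PDE 11 (2018).
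- [DLR] T. Darvas, C. H. Lu, Y. Rubinstein, *Quantization in geometric pluripotential theory*, Comm. Pure Appl. Math. 73 (2020).
- [DR] T. Darvas, Y. Rubinstein, *Kiselman's principle, the Dirichlet problem for the Monge–Ampère equation, and rooftop obstacle problems*, J. Math. Soc. Japan 68 (2016).
- [DZ] A. Deleporte, S. Zelditch, *Real-analytic geodesics in the Mabuchi space of Kähler metrics and quantization*, arXiv:2210.00763.
- [Do] S. K. Donaldson, *Scalar curvature and projective embeddings, II*, Q. J. Math. 56 (2005).
- [F1] S. Finski, *Toeplitz operators, submultiplicative filtrations and weighted Bergman kernels*, arXiv:2411.05566.
- [F2] S. Finski, *Geometric quantization on big line bundles*, arXiv:2512.10466.
- [F3] S. Finski, *On the localization of the Bergman kernel and applications to Toeplitz theory*, arXiv:2508.03416.
- [Hi] T. Hisamoto, *Metric entropy of Kähler potentials*, arXiv:2609.29002.
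- [LS] T. Leblé, S. Serfaty, *Large deviation principle for empirical fields of Log and Riesz gases*, Invent. Math. 210 (2017).
- [LV] L. Lempert, L. Vivas, *Geodesics in the space of Kähler metrics*, Duke Math. J. 162 (2013).
- [MM] X. Ma, G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Progr. Math. 254 (2007).
- [SZ] J. Song, S. Zelditch, *Bergman metrics and geodesics in the space of Kähler metrics on toric varieties*, Anal. PDE 3 (2010).
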